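\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}
\newtheorem{notat}[lemma]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Sel}{\mathrm{Sel}}
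\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\CTP}{\mathrm{CTP}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\PA}{P^{\mathrm{Alt}}}

\title{\sffamily\bfseries Secondary terms and higher Selmer groups\\ in cubic twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koymans and Smith found the limiting distribution of the $3$-Selmer rank in the cubic twist family $y^2=x^3+dn^2$, $n\le H$, with error $O((\log\log H)^{-1/4})$. We determine the secondary term for every $d$, and we do so for the joint distribution of the $3^k$-Selmer ranks up to any fixed level. It lies on the scale $(\log H)^{-1/3}$ if $d$ or $-3d$ is a square, as for the curves $x^3+y^3=n$, and on the scale $(\log\log H)^{-1/2}$ otherwise. We also show that only $O(H/(\log H)^c)$ of the twists have rank at least two.

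The proof presents all the $3^\infty$-Selmer groups in the family by specializations of one matrix over a group ring. The higher Cassels--Tate pairings then become polynomial phases, which we estimate with a large sieve over fields of growing degree.
\end{abstract}

\section{Introduction}
For nonzero integers $d$ and $n$, consider the elliptic curve
\[E_{d,n}: y^2=x^3+dn^2.\]
With $d$ fixed, these are the cubic twists of a curve of $j$-invariant $0$, and $d=-432$ gives the curves $x^3+y^3=n$. There is a rational $3$-isogeny $\sqrt{-3}$ between $E_{d,n}$ and $E_{-27d,n}$, and for most $n$ one of these two curves has a very large $3$-Selmer group. Koymans and Smith \cite{KS1} showed that the $3$-Selmer rank of the other has a limiting distribution. This paper is about how that limit is approached, and about the higher Selmer groups.

\begin{mydef}
For an elliptic curve $E/\Q$, put $\rk_{3^k}E=\dim_{\FF_3}3^{k-1}\big((\Sel^{3^\infty}E)[3^k]\big)$. Call $d$ \emph{special} if $d$ or $-3d$ is a square, and \emph{generic} otherwise. Let $E^*_{d,n}$ be $E_{d,n}$ if $d$ is a square and $E_{-27d,n}$ if $-3d$ is a square. For generic $d$, let it be whichever of these two curves has smaller $\rk_3$, with ties resolved in favor of $E_{d,n}$. We write
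\[r_{3^k}(d,n)=\rk_{3^k}E^*_{d,n},\qquad r_{3^\infty}(d,n)=\lim_{k\to\infty}r_{3^k}(d,n).\]
The limit is the $3^\infty$-Selmer corank, an upper bound for the rank of $E_{d,n}$. Finally, $\PA(r\mid u)$ is the probability that a uniformly random alternating $u\times u$ matrix over $\FF_3$ has kernel of dimension $r$, and
\[\alpha_r=3^{-r(r-1)/2}\prod_{i=1}^r(1-3^{-i})^{-1}\prod_{i\ge1}(1-3^{1-2i}).\]
\end{mydef}

\begin{theorem}[{\cite[Theorem 1.5]{KS1}}]\label{thm:KS}
For fixed $d$ and $r\ge 0$, the positive integers $n$ with $r_3(d,n)=r$ have density $\alpha_r/2$.
\end{theorem}

In \cite{KS1} this is stated as a density among the twists of root number $(-1)^r$, which form half of the family. The proof gives the error term $O((\log\log H)^{-1/4})$ for $n\le H$; see \cite[Theorem 6.6]{KS1}.

\subsection{Earlier work}
Alp\"oge, Bhargava and Shnidman \cite{ABS} found the average size of the $2$-Selmer group in these families, and Chan \cite{Chan} studied the $\sqrt{-3}$-Selmer groups for square $d$. The orders of magnitude of the $3$-Selmer moments were recently obtained in \cite[Example 7.5]{KS2}. Theorem \ref{thm:KS} shows that at least $31.95\%$ of the twists have rank zero.

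For quadratic twists, Smith \cite{Smi1,Smi2,Smi3} proved that almost every twist has $2^\infty$-Selmer corank at most one; see also \cite{KP} for class groups of cyclic fields. The bound for the exceptional proportion in \cite[Remark 1.3]{Smi1} is $\exp(-c(\log\log\log H)^{1/2})$. These results do not cover our family, which is parameterized by $H^1(G_\Q,\mu_3)$ and whose $\sqrt{-3}$-Selmer groups are large. A secondary term for the average size of the $2$-Selmer group over all elliptic curves was found by Shankar and Taniguchi \cite{ST}.

\subsection{Our results}
For $\rr=(r_1,\dots,r_k)$ with $r_1\ge\dots\ge r_k\ge0$, put
\[N_d(\rr,H)=\#\{1\le n\le H: r_{3^j}(d,n)=r_j\text{ for }j\le k\},\qquad \Pi(\rr)=\prod_{j<k}\PA(r_{j+1}\mid r_j).\]
For special $d$, let $\mathcal T_p(n)$ be the order of the cokernel divided by the order of the kernel of the isogeny $\sqrt{-3}$ on the $\Q_p$-points of $E^*_{d,n}$. Define the positive constant
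\[C_d=\frac1{8\,\Gamma(2/3)}\prod_p\left((1-p^{-1})^{-1/3}\int_{\Z_p}\mathcal T_p(n)\,dn\right),\]
with the primes taken in increasing order.

\begin{theorem}\label{thm:main}
Fix a nonzero integer $d$ and a sequence $\rr$ as above.
\begin{enumerate}
\item[(1)] If $d$ is special, then for every $\epsilon>0$
\[\frac{N_d(\rr,H)}H=\frac{\alpha_{r_1}\Pi(\rr)}2\left(1+\frac{C_d\,(3^{r_1}-4)}{(\log H)^{1/3}}\right)+O\big((\log H)^{-4/9+\epsilon}\big).\]
\item[(2)] If $d$ is generic, then
\[\frac{N_d(\rr,H)}H=\frac{\alpha_{r_1}\Pi(\rr)}2+\frac{\gamma(\rr)}{\sqrt{\pi\log\log H}}+O\big((\log\log H)^{-3/2}\big),\]
where $\gamma(\rr)$ is given by \eqref{eq:gamma} and does not depend on $d$. For instance,
\[\gamma(0)=-\alpha_0\sum_{a\in\Z}\Big(1-\prod_{i>|a|}(1-9^{-i})\Big)\approx-0.0988.\]
\end{enumerate}
The implicit constants depend on $d$, $\rr$ and $\epsilon$.
\end{theorem}

The case $k=1$ gives the true rate of convergence in Theorem \ref{thm:KS} for every $d$. The main terms agree with the model of \cite{BKLPR}, and the secondary terms come from twists whose Tamagawa ratio is unusually close to $1$. We can also let the level grow with the number $\nu(n)$ of distinct prime factors of $n$.

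\begin{theorem}\label{thm:rank}
There is an absolute constant $c>0$ with the following property. Fix a nonzero integer $d$. Uniformly for $1\le\nu\le10\log\log H$,
\[\frac{\#\{n\le H:\nu(n)=\nu,\ r_{3^\infty}(d,n)\ge2\}}{\#\{n\le H:\nu(n)=\nu\}}\ll e^{-c\nu}.\]
Moreover, $r_{3^\infty}(d,n)$ takes each of the values $0$ and $1$ for $H/2+O(H(\log H)^{-c})$ positive integers $n\le H$.
\end{theorem}

\begin{corollary}\label{cor:cubes}
We have $L(E_{d,n},1)\ne0$ for all but $O(H(\log H)^{-c})$ of the $n\le H$ with root number $+1$. The number of $n\le H$ that are sums of two rational cubes is at most $H/2+O(H(\log H)^{-c})$. It equals $H/2+O(H(\log H)^{-c})$ if $r_{3^\infty}(-432,n)=1$ always implies that $E_{-432,n}$ has rank one.
\end{corollary}

The last hypothesis is a case of the converse theorem announced in \cite{OA} and discussed in \cite{BT2}. Nothing else in this paper depends on it.

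Theorem \ref{thm:rank} falls short of the expected truth, which is a saving of a power of $H$; see \cite{Wat}. Any bound $o(H/\log H)$ for the exceptional set would cover almost all prime $n$, whereas our method needs many prime factors. We have not tried to optimize $c$.

\subsection{Higher pairings as polynomial phases}
The Selmer ranks are governed by a sequence of pairings, each defined on the kernel of the one before. Smith's basic observation \cite{Smi1} is that alternating sums of these pairings over suitable cubes of twists are Frobenius symbols. We use this idea, as well as his grids and his use of auxiliary primes at which the Selmer classes are unramified. From \cite{KS1} we take the idea of removing lower order conditions by repeated use of Cauchy--Schwarz, which is applied there to the first pairing.

The difficulty in combining these ideas is that a higher pairing is defined only where the earlier pairings vanish. We get around it by writing all the Selmer groups in terms of one matrix over a group ring. This is a version of the Alexander matrix of Fox calculus, which Morishita \cite{Mor} used to describe class groups of cyclic fields. Its entries involve arbitrary choices, but they are defined for every twist, and each difference operator gains a factor $\sqrt{-3}$. Hence $k+2$ differences kill every condition needed to define the $k$-th pairing, and turn the pairing itself into a bilinear symbol over a field of degree $O(3^k)$. This allows $k$ to be a small multiple of $\log\log H$.

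Theorem \ref{thm:main} (1) needs one more ingredient. The Selmer group may contain a class that is unramified at all large primes, and the natural bound for the frequency of this event is as large as the secondary term. We cannot discard these twists, so we prove equidistribution for them as well.

Section \ref{sec:cocycles} constructs the matrix and the symbols, and Section \ref{sec:sieve} gives the large sieve. Section \ref{sec:twists} recalls the structure of the Selmer groups and analyzes a random model. We prove equidistribution of the pairings in Section \ref{sec:grids} and deduce the theorems in Section \ref{sec:final}.

\section{Universal cocycles and higher symbols}\label{sec:cocycles}
\begin{notat}
Replacing $d$ by $-27d$ if necessary, we assume that $-3d$ is not a square. Thus $d$ is special exactly when it is a square. Fix $0<\delta<10^{-3}$, let $H$ be large, and put
\[\LL=\log\log H,\qquad y=\exp\big((\log H)^\delta\big).\]
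Implicit constants may depend on $d$ and $\delta$, except that those in $O(\delta)$ are absolute.

Let $\iota\in G_\Q$ be complex conjugation, $\zeta=e^{2\pi i/3}$, $K=\Q(\zeta)$ and $F=K(\sqrt d)$. Let $\varepsilon$ be the character of $\Q(\sqrt d)/\Q$. Put $\OO=\Z_3[\zeta]$ and $\varpi=\zeta^2-\zeta$, so that $\varpi^2=-3$. The homomorphism $\lg:1+\varpi\OO\to\FF_3$ sends $z$ to $(z-1)/\varpi$ modulo $\varpi$, and $\lg\zeta=1$. For $a\in\FF_3$ we write $\ee(a)=e^{2\pi ia/3}$.

The group $G_K$ acts on $W=E_{d,1}[3^\infty]\cong\Q_3(\zeta)/\OO$ by a character $\rho:G_K\to\OO^\times$ unramified outside $6d$. The group $G_\Q$ acts on $M=W[\varpi]$ by $\varepsilon$; we identify $M$ with $\FF_3$. Put $\chi_n(g)=g(n^{2/3})/n^{2/3}$ for $g\in G_K$. The twisting isomorphism identifies $E_{d,n}[3^\infty]$ with the module $W_n$, which is $W$ with $G_K$ acting by $\rho_n=\rho\chi_n$ \cite[Section 4.1]{KS1}.
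\end{notat}

\subsection{Generators}
Fix a finite set $\VV_0$ of primes of $K$, stable under $\iota$ and containing those over $6d$, such that no nonzero class in $H^1(G_K,M)$ is unramified outside $\VV_0$ and trivial at every prime in $\VV_0$. Such a set exists by Chebotarev's theorem. Let $\VV\supseteq\VV_0$ be an $\iota$-stable set of $O(\LL)$ primes lying over rational primes $\le y$. Let $S$ be the set of places over $\infty$ and over the primes $\le H$, and put
\[\GG=\Gal(K_S/K),\qquad \Omega=\Gal\big(K(\sqrt[3]p:p\le H)/K\big),\]
where $K_S$ is the maximal extension unramified outside $S$.

A prime $p\le H$ not under $\VV$ is \emph{split} if it splits completely in $F$, \emph{inert} if $p\equiv2\bmod3$, and \emph{silent} otherwise. There are no silent primes if $d$ is special. Over a silent prime, all local cohomology groups of $M$ vanish. A prime $\mfp$ of $K$ over a split or inert prime $p$ is called \emph{active}, and its decomposition group $G_\mfp$ acts trivially on $M$.

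For active $\mfp$, we choose a Frobenius element $\sigma_\mfp\in G_\mfp$ and a lift $\tau_\mfp$ of a generator of tame inertia with $\chi_p(\tau_\mfp)=\zeta$, subject to the following rules. If $p$ is split, we require $\sigma_{\bar\mfp}=\iota\sigma_\mfp\iota$ and $\tau_{\bar\mfp}=\iota\tau_\mfp^{-1}\iota$, and we put $\iota_p=\iota$. If $p$ is inert, we take a Frobenius element $\iota_p\in G_\Q$ with the same image as $\iota$ in $\Omega\rtimes\langle\iota\rangle$, and put $\sigma_\mfp=\iota_p^2$. This is possible for a suitable decomposition group, since all elements of $\Omega\iota$ are conjugate. In both cases
\begin{equation}\label{eq:conj}
\iota_p\tau_\mfp\iota_p^{-1}\equiv\tau_{\bar\mfp}^{-1}\quad\text{modulo cubes and wild inertia.}
\end{equation}
By the formula for the tame Hilbert symbol, we may fix an isomorphism $M\otimes M\cong\mu_3$ of $G_K$-modules such that, at every active prime,
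\begin{equation}\label{eq:inv}
3\,\inv_\mfp(f\cup f')=f(\sigma_\mfp)f'(\tau_\mfp)-f(\tau_\mfp)f'(\sigma_\mfp)\quad\text{for }f,f'\in H^1(G_\mfp,M).
\end{equation}

By the choice of $\VV_0$ and Poitou--Tate duality \cite[Chapter VIII]{NSW}, the group $H^2(\GG,M)$ injects into $\prod_{w\in S}H^2(G_w,M)$, and a cocycle in $Z^1(\GG,M)$ may take arbitrary values at the $\tau_\mfp$. The cocycles vanishing at all $\tau_\mfp$ form a space of dimension at most $|\VV|+O(1)$. So there is a set $\XX_0\subset\GG$ of size $O(\LL)$ such that, with $\XX=\XX_0\sqcup\{\tau_\mfp:\mfp\text{ active}\}$, evaluation is an isomorphism
\begin{equation}\label{eq:eval}
Z^1(\GG,M)\cong M^{\XX}.
\end{equation}

Let $R=\OO[\Omega]$, a local ring with residue field $\FF_3$. We let $g\in\GG$ act on any $R$-module by $\rho(g)[g]$. Every composition factor of a finite $R$-module is then $M$. For $n\le H$, the character $\chi_n$ gives a ring homomorphism $R\to\OO$, and this makes $W_n$ an $R$-module with the correct Galois action.

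\begin{lemma}\label{lem:coeff}
There are elements $a_\lambda(g)\in R$, for $\lambda\in\XX$ and $g\in\GG$, such that
\[f(g)=\sum_{\lambda\in\XX}a_\lambda(g)f(\lambda)\]
for every finite $R$-module $N$ and every $f\in Z^1(\GG,N)$. For $g\in\XX$ we may take $a_\lambda(g)=\mathbf 1_{\lambda=g}$.
\end{lemma}
\begin{proof}
By \eqref{eq:eval} and induction on length, evaluation on $\XX$ is injective for finite $R$-modules, and hence for $I=\mathrm{Hom}(R,\Q_3/\Z_3)$. The $R$-module $I$ is injective, with endomorphism ring $R$. So the map $f\mapsto f(g)$ extends from $Z^1(\GG,I)\subseteq I^\XX$ to a map $I^\XX\to I$, which is given by elements $a_\lambda(g)$ of $R$. Every finite $R$-module embeds in a power of $I$.
\end{proof}

We fix these elements. For $v\in N^\XX$, let $f_v$ be the function $g\mapsto\sum_\lambda a_\lambda(g)v_\lambda$. For $w\in\VV$, let $\Sigma_w$ be a set of $O(1)$ topological generators of $G_w$ \cite[Theorem 7.4.1]{NSW}. For active $w$, put $\Sigma_w=\{\sigma_w,\tau_w\}$. In either case, a cocycle on $G_w$ with values in a finite $R$-module is determined by its values on $\Sigma_w$.

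\begin{lemma}\label{lem:locglob}
Let $N$ be a finite $R$-module and let $v\in N^\XX$.
\begin{enumerate}
\item[(1)] Let $N_0\cong M$ be a submodule. If $f_v$ modulo $N_0$ is a cocycle that lifts to $N$ locally at every prime that is active or in $\VV$, then $f_v$ is a cocycle.
\item[(2)] If $f_v$ agrees on $\Sigma_w$ with some $h_w\in Z^1(G_w,N)$ for every $w$ that is active or in $\VV$, then $f_v$ is a cocycle, and it restricts to $h_w$ on $G_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the obstruction to lifting lies in $H^2(\GG,M)$ and is locally trivial on $S$. So a lift $f$ exists. By \eqref{eq:eval}, we may adjust it so that $f(\lambda)=v_\lambda$ for all $\lambda$, and then $f=f_v$ by Lemma \ref{lem:coeff}. Part (2) follows from (1) by induction on the length of $N$.
\end{proof}

\subsection{Construction of the symbol}
\begin{mydef}\label{def:symbol}
Take $k\ge0$ and distinct primes $p_1,p_1',\dots,p_k,p_k'\le H$ not under $\VV$. Put $L=F(\sqrt[3]{p_l/p_l'}:l\le k)$, and let $G\cong\Gal(L/F)$ be the corresponding quotient of $\Omega$. Let $\partial:\FF_3[G]\to\FF_3$ be the linear map with
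\[\partial(g)=\prod_{l\le k}\lg\chi_{p_l/p_l'}(g)\quad\text{for }g\in G.\]
We also regard $\partial$ as a function on $R$. For active $\mfp$ and $\mfq$, define
\[\{\mfp,\mfq\}=\partial\big(a_{\tau_\mfp}(\sigma_\mfq)\big).\]
Let $\VV'$ consist of $\VV$ and the active primes over the $p_l$ and $p_l'$. Two active primes $\mfp,\mfp'$ that split completely in $L$ are \emph{equivalent} if $a_{\tau_\mfp}(g)$ and $a_{\tau_{\mfp'}}(g)$ have the same image in $\FF_3[G]$ for all $w\in\VV'$ and $g\in\Sigma_w$. For $k\le\LL$, there are $\exp(O(3^k\LL))$ equivalence classes.
\end{mydef}

The map $\partial$ computes iterated differences. For $a\in R$ and $m\le H$, we have
\begin{equation}\label{eq:diff}
\sum_{p_l^*\in\{p_l,p_l'\}}\pm\,\chi_{mp_1^*\cdots p_k^*}(a)\equiv\varpi^k\,\partial(a)\pmod{\varpi^{k+1}},
\end{equation}
where each choice $p_l^*=p_l'$ contributes a sign $-1$. Indeed, for $a=g\in\Omega$ the left side is $\chi_m(g)\prod_l(\chi_{p_l}(g)-\chi_{p_l'}(g))$.

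\begin{proposition}[Characters and reciprocity]\label{prop:symbol}
Let $\mfp$ and $\mfp'$ be equivalent.
\begin{enumerate}
\item[(1)] There is a homomorphism $\theta_{\mfp,\mfp'}:G_L\to\FF_3$, unramified outside $\mfp\mfp'$, with $\theta_{\mfp,\mfp'}(\sigma_\mfq)=\{\mfp,\mfq\}-\{\mfp',\mfq\}$ for all active $\mfq$ that split completely in $L$. If $\mfp\neq\mfp'$, then
\[\theta_{\mfp,\mfp'}(g\tau_\mfp g^{-1})=\varepsilon(g)\partial(g)\quad\text{for }g\in G_K.\]
\item[(2)] If $\mfq$ and $\mfq'$ are equivalent and distinct from $\mfp$ and $\mfp'$, then
\[\{\mfq,\mfp\}-\{\mfq',\mfp\}-\{\mfq,\mfp'\}+\{\mfq',\mfp'\}=(-1)^k\big(\{\mfp,\mfq\}-\{\mfp',\mfq\}-\{\mfp,\mfq'\}+\{\mfp',\mfq'\}\big).\]
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\mfp\ne\mfp'$ and $\mfq\ne\mfq'$. Let $f$ be the image of $a_{\tau_\mfp}-a_{\tau_{\mfp'}}$ in $N=\FF_3[G]$. We check the hypothesis of Lemma \ref{lem:locglob} (2). For $w\in\VV'$ we take $h_w=0$. At $\mfp$ and $\mfp'$ the action on $N$ is trivial, and a homomorphism may take any values on $\Sigma_w$. At any other active prime, $N$ is unramified and $f(\tau_w)=0$, so an unramified cocycle will do. Thus $f$ is a cocycle. It satisfies $f(g\tau_\mfp g^{-1})=g\cdot f(\tau_\mfp)=\varepsilon(g)[g]$, and we take $\theta_{\mfp,\mfp'}=\partial\circ f$ on $G_L$.

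For (2), let $f'$ be the cocycle attached to $\mfq,\mfq'$, and let $*$ be the involution $g\mapsto g^{-1}$ of $N$. The pairing $(a,a')\mapsto\partial(aa'^*)$ is Galois invariant. The corresponding cup product $f\cup f'$ is locally trivial away from our four primes. By \eqref{eq:inv} and global reciprocity,
\[\partial\big(f(\sigma_\mfq)-f(\sigma_{\mfq'})\big)=\partial\big((f'(\sigma_\mfp)-f'(\sigma_{\mfp'}))^*\big).\]
Now use $\partial(a^*)=(-1)^k\partial(a)$.
\end{proof}

\section{Bilinear character sums}\label{sec:sieve}
We need a large sieve with explicit dependence on the degree. Lengthening one variable by H\"older's inequality is a standard device; compare \cite{FIMR} and \cite[Section 5]{Smi1}.

\begin{lemma}\label{lem:sieve}
Let $L'$ be a number field of degree $D$ and discriminant $\Delta$, and let $\Xi$ be a finite set of primitive Hecke characters of $L'$ of finite order. Suppose that $|\Xi|\le Q$ and that $|\Delta|\,\mathrm N\mathfrak f\le Q$ for the conductor $\mathfrak f$ of each $\xi\in\Xi$. Let $B\ge3$, and let $\mathcal B$ be a set of at most $B$ prime ideals of norm at most $B$. If $\ell\ge D$ is an integer with $B^\ell\ge Q^8$, and if $|\beta_\mfq|\le1$, then
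\[\sum_{\xi\in\Xi}\Big|\sum_{\mfq\in\mathcal B}\beta_\mfq\,\xi(\mfq)\Big|\ll\ell\,(\log B)^{1/2}\,B\,|\Xi|^{1-1/(2\ell)},\]
with an absolute implicit constant.
\end{lemma}
\begin{proof}
Write the left side as $|\Xi|\,T$ and put $x=B^\ell$. The $\ell$-th power of the inner sum is $\sum_{\mathrm N\mfn\le x}\beta'_\mfn\xi(\mfn)$ with $\sum|\beta'_\mfn|^2\le\ell!\,x$. We apply H\"older's inequality in $\xi$, exchange the sums, and apply Cauchy--Schwarz in $\mfn$. This gives
\[T^{2\ell}\le\frac{e\,\ell!\,x}{|\Xi|^2}\sum_{\xi,\xi'\in\Xi}\Big|\sum_\mfn\xi(\mfn)\overline{\xi'(\mfn)}e^{-\mathrm N\mfn/x}\Big|.\]
For $\xi=\xi'$, the inner sum is at most $ex\,\zeta_{L'}(1+1/\log x)\le ex(1+\log x)^D$. For $\xi\ne\xi'$, the associated Dirichlet series is entire. On the line $\frac12+it$ it is at most $Q^3(C(1+|t|))^D$ with $C$ absolute, by the convexity bound \cite[Theorem 5]{Rad}; here a factor $Q^2$ accounts for the missing Euler factors. By Mellin inversion, the inner sum is then at most $(C'D)^DQ^3x^{1/2}\le(C'D)^Dx/|\Xi|$. As $D\le\ell\le\log x$, we get $T^{2\ell}\le\ell!\,x^2(C''\log x)^\ell/|\Xi|$.
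\end{proof}

We apply this in the following situation. Let $y\le P,P'\le2H$. Let $L/F$ be generated by at most $\delta\LL/20$ cube roots of rational numbers, and suppose that $L/\Q$ is ramified at $O(\LL)$ primes, all at most $\min(P,H)$. Let $\mathcal A$ be a set of primes $p\le P$ unramified in $L$, with a base point $p_0$. Let $\mathcal B$ be a set of primes $q\le P'$ with a common Frobenius in $F/\Q$, each with a chosen active factor $\mfq$ that splits completely in $L$. The $\iota_q$ all have the same restriction to $L$; let $\jmath$ be one of them.

\begin{proposition}\label{prop:bilinear}
For $p\in\mathcal A$, let $\theta_p,\theta_p':G_L\to\FF_3$ be homomorphisms unramified outside $pp_0$, with $\theta_p'=\theta_p$ if the primes in $\mathcal B$ are inert. Suppose that
\[\xi_p(g)=\theta_p(g)+\theta_p'(\jmath g\jmath^{-1})\]
is ramified at some prime over $p$ whenever $p\ne p_0$. Put $\Theta(p,q)=\theta_p(\sigma_\mfq)+\theta_p'(\sigma_{\bar\mfq})$ in the split case and $\Theta(p,q)=\theta_p(\sigma_\mfq)$ in the inert case. Then, for $|\beta_q|\le1$,
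\[\sum_{p\in\mathcal A}\Big|\sum_{q\in\mathcal B}\beta_q\,\ee(\Theta(p,q))\Big|\ll PP'\exp\big(-(\log H)^{4\delta/5}\big).\]
\end{proposition}
\begin{proof}
In the split case, put $L'=L$ and note that $\Theta(p,q)=\xi_p(\sigma_\mfq)$. In the inert case, let $L'$ be the subfield of index two fixed by $\jmath$. Composing $\theta_p$ with the transfer $G_{L'}\to G_L^{\mathrm{ab}}$ extends $\xi_p$ to $G_{L'}$, and $\Theta(p,q)=\theta_p(\iota_q^2)=\xi_p(\iota_q)$. In both cases, $\ee(\Theta(p,q))$ is the value of a Hecke character of $L'$ at a prime of norm $q$ that does not depend on $p$. These characters have conductor dividing $pp_0$, and they are distinct because of their ramification.

We have $D=[L':\Q]\ll(\log H)^{\delta/18}$ and $\log|\Delta|\ll D\LL\log P$ by \cite[Proposition 6]{Ser}. So Lemma \ref{lem:sieve} applies with $B=P'$ and some $\ell\ll D\LL\max(1,\log P/\log P')$. The result follows, since $\ell^{-1}\log P\gg(\log H)^\delta/(D\LL)$.
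\end{proof}

\section{Cubic twist families}\label{sec:twists}
\subsection{The Cassels--Tate pairings}
For a place $w$ of $K$, let $\WW_w\subseteq Z^1(G_w,W_n)$ be the group of cocycles whose class lies in the image of $E_{d,n}(K_w)\otimes\Q_3/\Z_3$. It is a divisible $\OO$-module that depends only on the restriction of $\chi_n$ to $G_w$. For $w\nmid3$, it consists of the coboundaries. These conditions define $\Sel_n=\Sel^{3^\infty}(E_{d,n}/K)$.

The involution $\iota$ acts on $\Sel_n$ and anticommutes with $\varpi$. We mark its eigenspaces with signs, so that $\Sel_n^+=\Sel^{3^\infty}E_{d,n}$ and $\Sel_n^-=\Sel^{3^\infty}E_{-27d,n}$. Put
\[t_k^\pm=\dim\big(\varpi^{k-1}\Sel_n[\varpi^k]\big)^\pm\quad\text{for }k\ge1.\]
Taking the kernel and image of $\varpi$ on $3^{k-1}\Sel_n[3^k]$ gives
\begin{equation}\label{eq:ranks}
\rk_{3^k}E_{d,n}=t_{2k-1}^++t_{2k}^-,\qquad \rk_{3^k}E_{-27d,n}=t_{2k-1}^-+t_{2k}^+.
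\end{equation}

The Cassels--Tate pairing on $\Sel_n$ is alternating and $\iota$-invariant, its kernel is the divisible subgroup, and the adjoint of $\varpi$ is $-\varpi$ \cite{Cas}. As in \cite[Section 2.1]{Smi3}, the rule
\[\langle\varpi^{k-1}a,\psi\rangle_k=3\,\CTP(a,\psi)\in\FF_3\]
defines a pairing on $\varpi^{k-1}\Sel_n[\varpi^k]$ with kernel $\varpi^k\Sel_n[\varpi^{k+1}]$. The properties just listed give
\begin{equation}\label{eq:type}
\langle\psi,\phi\rangle_k=(-1)^k\langle\phi,\psi\rangle_k,\qquad\langle\iota\phi,\iota\psi\rangle_k=(-1)^{k-1}\langle\phi,\psi\rangle_k.
\end{equation}
A bilinear form or a $2$-tensor with these two symmetries is said to have \emph{type $k$}. The tensors of type $k$ are dual to the forms of type $k$. For odd $k$, such a form is a pair of alternating forms on the two eigenspaces. For even $k$, it is a pairing between the eigenspaces. In either case its rank is even.

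We use the following standard formula \cite{Cas,Fis}, fixing the sign of $\CTP$ so that it holds. Suppose that $a\in\Sel_n$ is represented by $\varpi f$ for a global cocycle $f$, and choose $h_w\in\WW_w$ with $\varpi h_w=\varpi f$ on $G_w$. Then, for a Selmer cocycle $f'$ with values in $M$,
\begin{equation}\label{eq:ctp}
\CTP(a,f')=\sum_w\inv_w\big((f-h_w)\cup f'\big).
\end{equation}

\subsection{The Tamagawa ratio}
For a rational place $v$, let $\mathcal T_v(n)$ be the order of the cokernel divided by the order of the kernel of $E_{d,n}(\Q_v)\to E_{-27d,n}(\Q_v)$. Define an integer $u(n)$ by
\[3^{-u(n)}=|H^0(G_\Q,M)|^2\prod_v\mathcal T_v(n).\]
For special $d$, the right side is $3\prod_p\mathcal T_p(n)$. The local computation in \cite[Section 4.2]{KS1} gives
\begin{equation}\label{eq:u}
u(n)=u_0(n)+\sum_{\substack{p\equiv2\bmod3\\ p\nmid6d,\ 3\nmid v_p(n)}}\left(\frac dp\right),
\end{equation}
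where $u_0(n)$ depends only on the class of $n$ in $\prod_{p\mid6d}\Q_p^\times/(\Q_p^{\times})^3$.

Suppose that some prime $p\nmid6d$ divides $n$ exactly once. The $\varpi$-Selmer group over $K$ then maps onto $\Sel_n[\varpi]$ with trivial kernel if $d$ is generic, and with kernel a line in the minus eigenspace if $d$ is special. So the Greenberg--Wiles formula \cite[Section 4.2]{KS1} reads
\begin{equation}\label{eq:index}
t_1^--t_1^+=u(n).
\end{equation}

\begin{lemma}\label{lem:SD}
Each parity of $u(n)$ occurs for $H/2+O(H/\log H)$ integers $n\le H$. If $d$ is special, then $\sum_{n\le H}9^{-u(n)}\ll H(\log H)^{-4/9}$, and for any integer $r$
\[\frac1H\sum_{\substack{n\le H\\ u(n)\equiv r\bmod2}}3^{-u(n)}=\frac{12\,C_d}{(\log H)^{1/3}}+O\big((\log H)^{-2/3}\big).\]
If $d$ is generic, then uniformly for $a\in\Z$
\[\frac1H\#\{n\le H:u(n)=a\}=(\pi\LL)^{-1/2}+O\big((1+a^2)\LL^{-3/2}\big).\]
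\end{lemma}
\begin{proof}
Expanding $z^{u_0(n)}$ in characters writes $z^{u(n)}$ as a finite linear combination of multiplicative functions. A character that is nontrivial on the units introduces a cubic Dirichlet character, and the resulting function has mean $0$ on the primes. For the other characters, the mean is $\beta(z)=(1+z)/2$ if $d$ is special and $\beta(z)=(2+z+z^{-1})/4$ if $d$ is generic. The Selberg--Delange method \cite[Chapter II.5]{Ten} gives
\[\frac1H\sum_{n\le H}z^{u(n)}=g(z)(\log H)^{\beta(z)-1}+O(1/\log H),\]
uniformly for $|z|=1$, and for $1/9\le|z|\le1$ in the special case. Here $g$ is holomorphic and $g(1)=1$. In the special case, the usual Euler product for the leading constant gives $g(1/3)=24C_d$. The choices $z=-1$, $1/9$ and $\pm1/3$ prove the first three claims. For the last, the proportion in question is
\[\frac1{2\pi}\int_{-\pi}^{\pi}g(e^{it})e^{-iat}e^{-\LL(1-\cos t)/2}\,dt+O(1/\log H),\]
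and we expand at $t=0$, where the linear term integrates to zero.
\end{proof}

\subsection{The random model}
For $u\in\Z$, we define a Markov chain $(t_k^+,t_k^-)_{k\ge1}$. It starts at $(a,a+u)$, where $a\ge\max(0,-u)$, with probability
\begin{equation}\label{eq:start}
3^{-a(a+u)}\prod_{i>a}(1-3^{-i})\prod_{i=1}^{a+u}(1-3^{-i})^{-1}.
\end{equation}
The $k$-th step passes to the kernel of a uniformly random form of type $k$. The dimensions of the two kernels of a uniformly random $e^+\times e^-$ matrix with $e^--e^+=u$ follow the law \eqref{eq:start} up to $O(3^{-\max(e^+,e^-)})$ in total variation \cite[Theorem 1.1]{FG}. Conditioning on the Tamagawa ratio in this way goes back to Kane and Klagsbrun \cite{KK}.

Let $P_u(\rr)$ be the probability that the first $k$ ranks of $E^*_{d,n}$, computed from this chain by \eqref{eq:ranks}, are $r_1,\dots,r_k$. It vanishes unless $u\equiv r_1\bmod2$.

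\begin{lemma}\label{lem:model}
Fix $\rr$, and let $u\equiv r_1\bmod2$. If $d$ is special, then
\[P_u(\rr)=\alpha_{r_1}\Pi(\rr)\Big(1+\frac{3^{r_1}-4}{24}\,3^{-u}\Big)+O(9^{-u}).\]
If $d$ is generic, then $P_u(\rr)=\alpha_{r_1}\Pi(\rr)+O(3^{-|u|})$, and $P_{2a}(0)=\alpha_0\prod_{i>|a|}(1-9^{-i})$.
\end{lemma}
\begin{proof}
For the two estimates we may take $u$ large and positive, using symmetry in the generic case. By \eqref{eq:start}, $t_1^+$ equals $0$ and $1$ with probabilities $1-\frac123^{-u}$ and $\frac123^{-u}$, up to $O(9^{-u})$. Counting alternating matrices by their kernel gives, for $u\ge r$ of the same parity,
\[\PA(r\mid u)=\alpha_r\frac{\prod_{i=u-r+1}^u(1-3^{-i})}{\prod_{i>(u-r)/2}(1-3^{1-2i})}=\alpha_r\Big(1+\Big(\frac12-\frac{3^r}8\Big)3^{-u}\Big)+O(9^{-u}).\]
Also $\alpha_{r-1}=\alpha_r(3^r-1)/3$, where $\alpha_{-1}=0$. So $t_1^++t_2^-=r$ with probability
\[\alpha_r\Big(1+\Big(\frac{3^r-1}6-\frac{3^r}8\Big)3^{-u}\Big)+O(9^{-u}).\]

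If $t_1^+\le1$, the sequence $t_{2j-1}^++t_{2j}^-$ is a Markov chain with transition probabilities $\PA$. This is clear from a state $(0,r)$. From a state $(1,r-1)$, the even step reveals the first row of a random alternating $r\times r$ matrix. The odd step then reveals the remaining form, which has size $r-2$ if that row is nonzero and size $r-1$ otherwise. This proves the special case.

In the generic case, with probability $1-O(3^{-u})$ we have $t_1^+=0$ and $t_2^-<u$, so that $E^*_{d,n}=E_{d,n}$ and the same computation applies. Finally, for $a\ge0$, we have $P_{\pm2a}(0)=\PA(0\mid2a)\prod_{i>2a}(1-3^{-i})$.
\end{proof}

Using the generic model, we may therefore define
\begin{equation}\label{eq:gamma}
\gamma(\rr)=\sum_{u\equiv r_1\bmod2}\big(P_u(\rr)-\alpha_{r_1}\Pi(\rr)\big).
\end{equation}

\section{Pairings on grids of twists}\label{sec:grids}
\subsection{Coordinates for Selmer groups}
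\begin{mydef}
Put $\eta=(\log H)^{-100}$, and divide $(y,\infty)$ into the intervals $(y(1+\eta)^a,y(1+\eta)^{a+1}]$. A \emph{grid} consists of a positive integer $b$ with no prime factor above $y$, and a product $X=X_1\times\dots\times X_r$. Here $X_i$ is the set of primes in one of these intervals with a given Frobenius in $F/\Q$, and the intervals increase strictly with the \emph{index} $i$. For $x=(p_1,\dots,p_r)\in X$ we write $n=n(x)=bp_1\cdots p_r$. The grid is \emph{good} if $r\ge1$, $b\le\sqrt H$, $\nu(b)+r\le10\LL$, and $n(x)\le H$ for all $x$.
\end{mydef}

Fix a good grid, and let $\VV$ consist of $\VV_0$ and the primes dividing $b$. If $P_i$ is the upper end of the $i$-th interval, then $|X_i|\gg P_i(\log H)^{-101}$ by the prime number theorem for progressions.

We label the active primes over $p_1\cdots p_r$ by a set $\mathcal S$ of \emph{slots} that does not depend on $x$. A split index has two slots $s\ne\bar s$, an inert index has one slot $s=\bar s$, and a silent index has none. We write $\mfp_s$, $\sigma_s$ and $\tau_s$ for the objects attached to $s$ at the point $x$. Put $\Lambda=\XX_0\sqcup\mathcal S$, viewed as a subset of $\XX$ by $s\mapsto\tau_s$. A vector $v\in W^\Lambda$, extended by zero, defines a function $f_v:\GG\to W_n$. We write $\bar v$ for the restriction of $v$ to $\mathcal S$. Define
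\[A_{\lambda s}(x)=\chi_n\big(a_\lambda(\sigma_s)\big)-\mathbf 1_{\lambda=s}\,\frac{\rho_n(\sigma_s)-1}{\zeta-1}\in\OO,\qquad \ell_s(v)=\sum_{\lambda\in\Lambda}A_{\lambda s}(x)v_\lambda.\]
Call $v$ \emph{admissible} if, for each $w\in\VV$, the function $f_v$ agrees on $\Sigma_w$ with an element of $\WW_w$. Let $Z(x)$ be the module of admissible $v$ with $\ell_s(v)=0$ for all $s$.

\begin{lemma}
The map $v\mapsto f_v$ is an isomorphism from $Z(x)$ to the module of cocycles whose class lies in $\Sel_n$.
\end{lemma}
\begin{proof}
At a prime of good reduction away from $3$, the coboundaries are the unramified cocycles. Over a silent prime, every cocycle is a coboundary. At $\mfp_s$ we have $\rho_n(\tau_s)=\zeta$, so $f_v$ agrees with a coboundary on $\{\sigma_s,\tau_s\}$ exactly when $\ell_s(v)=0$. Now apply Lemmas \ref{lem:coeff} and \ref{lem:locglob} to the finite submodules of $W_n$.
\end{proof}

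For $k\ge1$, put $D_k=\varpi^{k-1}Z(x)[\varpi^k]\subseteq\FF_3^\Lambda$. Let $D_0$ be the space of all admissible vectors in $\FF_3^\Lambda=M^\Lambda$. Let $V_k$ be the image of $D_k$ under $v\mapsto\bar v$, which records the ramification of $f_v$. By \eqref{eq:conj}, the action of $\iota$ on $H^1(G_K,M)$ induces on $V_k$ the restriction of the involution
\begin{equation}\label{eq:iota}
(\iota\bar v)_s=-\varepsilon(\iota_p)\,\bar v_{\bar s}\qquad(\mfp_s\mid p)
\end{equation}
of $\FF_3^{\mathcal S}$. This involution does not depend on $x$.

The coboundaries form a divisible submodule of $Z(x)$. Its $\varpi$-torsion is a line $T$ contained in every $D_k$, and
\[D_k/T\cong\varpi^{k-1}\Sel_n[\varpi^k]\quad\text{for }k\ge1.\]
The image $\bar T$ of $T$ is zero if $d$ is generic, and is spanned by $(1,\dots,1)$ if $d$ is special. We write $\langle\ ,\ \rangle_{k,x}$ for the pullback of the $k$-th pairing to $D_k$. At level zero, we define
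\[\langle\phi,\psi\rangle_{0,x}=\sum_{s\in\mathcal S}\ell_s(\phi)\psi_s\quad\text{for }\phi,\psi\in D_0.\]

\begin{lemma}\label{lem:zero}
The pairing $\langle\ ,\ \rangle_{0,x}$ descends to a form of type $0$ on $V_0$, with kernel $V_1$.
\end{lemma}
\begin{proof}
The classes of the $f_\phi$ with $\phi\in D_0$ form the $\varpi$-Selmer group relaxed at the $\mfp_s$. The local conditions for $\varpi$ are their own annihilators. By Poitou--Tate duality, the image of $D_0$ in $\bigoplus_sH^1(G_{\mfp_s},M)$ is therefore its own annihilator. With \eqref{eq:inv}, this shows that the pairing is symmetric, so it descends to $V_0$.

Let $\phi_s^{\mathrm{ur}}$ be the projection of $f_\phi$ to the unramified line of $H^1(G_{\mfp_s},M)$ along the Selmer condition. Its value at $\sigma_s$ is $\ell_s(\phi)$, so the pairing is $3\sum_s\inv(\phi_s^{\mathrm{ur}}\cup f_\psi)$. Conjugation respects these projections and changes the sign of the isomorphism $M\otimes M\cong\mu_3$. This gives the second identity in \eqref{eq:type}.

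Clearly $D_1$ lies in the kernel. Conversely, if $\phi$ is in the kernel, then $(\phi_s^{\mathrm{ur}})_s$ is the image of some $\phi'\in D_0$. Then $\phi-\phi'$ lies in $D_1$ and has the same ramification as $\phi$.
\end{proof}

\subsection{Relationships among the pairings}
\begin{mydef}
Put $\Sigma=\XX_0\cup\bigcup_{w\in\VV}\Sigma_w$. For $k\ge1$, a \emph{class of level $k$} is the set of $x\in X$ with given values of
\begin{enumerate}
\item[(C1)] $\chi_n(g)$, for $g\in\Sigma$;
\item[(C2)] $\chi_n(a_\lambda(g))$ modulo $\varpi^k$, for $\lambda\in\Lambda$ and for $g\in\Sigma$ or $g=\sigma_s$;
\item[(C3)] $\rho_n(\sigma_s)$ in $(\OO/\varpi^{k+2})^\times$, for $s\in\mathcal S$.
\end{enumerate}
A \emph{class of level $0$} is defined by (C1), together with $\chi_n(a_\lambda(g))$ modulo $\varpi$ for those pairs in (C2) with $\lambda\in\XX_0$ or $g\in\Sigma$.
\end{mydef}

The classes of level $k+1$ refine those of level $k$. On a class of level $k$, the modules $\WW_w$ for $w\in\VV$ and $Z(x)[\varpi^k]$ are constant, and so are $D_0,\dots,D_k$, $T$ and $u(n)$.

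\begin{proposition}\label{prop:difference}
Let $x$ and $x'$ lie in the same class of level $k\ge0$, and let $\phi,\psi\in D_k$. Suppose that $\chi_n(a_\lambda(g))$ modulo $\varpi^{k+1}$ is the same at $x$ and $x'$ whenever $g\in\Sigma$ and $\phi_\lambda\neq0$. Then
\[\langle\phi,\psi\rangle_{k,x}-\langle\phi,\psi\rangle_{k,x'}=\sum_{\lambda,s}\phi_\lambda\psi_s\,\frac{A_{\lambda s}(x)-A_{\lambda s}(x')}{\varpi^k}\bmod\varpi.\]
\end{proposition}
\begin{proof}
For $k=0$ this is the definition. Otherwise, choose $v\in W^\Lambda$ with $\varpi^kv=\phi$ and $\varpi v\in Z(x)[\varpi^k]=Z(x')[\varpi^k]$. Since each $\WW_w$ is divisible, Lemma \ref{lem:locglob} (1) shows that $f_v$ is a cocycle at both points. We apply \eqref{eq:ctp} to $f=f_v$.

At $\mfp_s$, take the coboundary $h$ with $h(\tau_s)=v_s$. Then $f_v-h$ is unramified with value $\ell_s(v)$ at $\sigma_s$, and it contributes $\ell_s(v)\psi_s$. The other places outside $\VV$ contribute nothing. For $w\in\VV$, the contribution is determined by $\chi_n$, $f_v$ and $f_\psi$ on $\Sigma_w$. These agree at $x$ and $x'$ by hypothesis, as $\varpi^k$ kills $v_\lambda$ when $\phi_\lambda=0$. Subtracting gives the formula.
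\end{proof}

\subsection{Equidistribution}
Write $\omega\in D_k\otimes D_k$ as a matrix indexed by $\Lambda$, and let $\bar\omega$ be its $\mathcal S\times\mathcal S$ block. An index is \emph{free} for $\omega$ if the rows and columns of $\bar\omega$ at its slots vanish. Silent indices are always free.

\begin{mydef}\label{def:test}
We call $\omega$ a \emph{test vector} in each of the following cases.
\begin{enumerate}
\item[(a)] We have $k\ge1$, and $\bar\omega$ has type $k$. There are slots $s,s'$ at distinct indices $i,j$ with $\omega_{ss'}\ne0$, and there are $k$ free indices less than $i$.
\item[(b)] We have $k=0$, the block $\bar\omega$ is nonzero of type $0$, and some index is free.
\item[(c)] We have $k=1$, $d$ is special, and $\omega=\phi\otimes\psi$. Here $\phi\ne0$, $\bar\phi=0$ and $\iota f_\phi=-f_\phi$, while $\bar\psi$ is nonzero, satisfies $\iota\bar\psi=-\bar\psi$, and vanishes at some inert index.
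\end{enumerate}
\end{mydef}

\begin{theorem}\label{thm:equi}
Let $Y$ be a class of level $k\le\delta\LL/20$ in a good grid $X$, and let $\omega\in D_k\otimes D_k$ be a test vector. Write $\langle\omega\rangle_{k,x}$ for the value of the pairing on $\omega$. Then
\[\sum_{x\in Y}\ee\big(\langle\omega\rangle_{k,x}\big)\ll|X|\exp\big(-(\log H)^{\delta/2}\big).\]
\end{theorem}

In the proof, we lift elements of $\FF_3$ to $\{0,\pm1\}$. We let $\ee_k$ be an additive character of $\OO/\varpi^{k+1}$ with $\ee_k(\varpi^ka)=\ee(a)$. A function of two primes $p,q$ is called \emph{separable} if it is the sum of a function of $p$ and a function of $q$.

\begin{proof}[Proof in case (a)]
Let $J$ be a set of $k$ free indices less than $i$. We cut $Y$ into $\exp(O(\LL^2))$ pieces by fixing
\begin{enumerate}
\item[(C4)] $\chi_n(a_\lambda(g))$ modulo $\varpi^{k+1}$, for $\lambda\in\Lambda$ and $g\in\Sigma$;
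\item[(C5)] $\chi_{p_l}(\sigma_\mfp)$, for $l\in J$ and $\mfp\mid p_ip_j$.
\end{enumerate}
By Proposition \ref{prop:difference} and (C3), the summand on each piece is a constant multiple of $\ee_k(\Phi(x))$, where
\[\Phi(x)=\sum_{\lambda\in\Lambda,\ s''\in\mathcal S}\omega_{\lambda s''}\,\chi_n\big(a_\lambda(\sigma_{s''})\big).\]
Note that $\Phi$ is defined on all of $X$.

Fix the coordinates outside $J'=J\cup\{i,j\}$. A \emph{cube} is a choice of two primes $p_l,p_l'\in X_l$ for each $l\in J'$. Each function in (C1)--(C4) has trivial alternating sum or product over every cube. For (C1) and (C3), this holds because the function is a product of factors that each involve fewer than $k+2$ coordinates. For (C2) and (C4), the element $a_\lambda(g)$ involves at most two coordinates and at most one coordinate respectively, and we apply \eqref{eq:diff} in the remaining ones.

For the same reason, a term of $\Phi$ contributes to the alternating sum modulo $\varpi^{k+1}$ only if $\lambda$ and $s''$ are slots at two different indices in $J'$. As the indices in $J$ are free, these must be $i$ and $j$. Suppose that $p_l\ne p_l'$ for $l\in J$, and use these primes in Definition \ref{def:symbol}. By \eqref{eq:diff}, the alternating sum of $\Phi$ is $\varpi^k$ times the alternating sum, over $p\in\{p_i,p_i'\}$ and $q\in\{p_j,p_j'\}$, of
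\[\Psi(p,q)=\sum_{\mfp\mid p,\ \mfq\mid q}\big(\omega_{\mfp\mfq}\{\mfp,\mfq\}+\omega_{\mfq\mfp}\{\mfq,\mfp\}\big).\]
Here we have indexed entries of $\omega$ by the primes occupying the slots.

Write the indicator function of the conditions (C1)--(C4) as an average of characters, and keep the indicator function of (C5). Applying Cauchy--Schwarz once in each coordinate of $J'$, as in the box norm inequality \cite{Gow}, removes these characters. The $2^{k+2}$-th power of the modulus of the mean is bounded by an average over cubes, in which only cubes satisfying (C5) at every vertex contribute. For such a cube, the primes of $K$ over $p_i,p_i',p_j,p_j'$ split completely in $L$. The cubes with $p_l=p_l'$ for some $l\in J$ have proportion $O(y^{-1/2})$. Since $2^k\le(\log H)^{\delta/20}$, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{p\in X_i}\sum_{q\in X_j}\beta_p\beta'_q\,\ee(\Psi(p,q))\ll P_iP_j\exp\big(-(\log H)^{3\delta/4}\big)
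\end{equation}
for coefficients of modulus at most $1$ that are supported on primes with this splitting property.

Subdivide $X_i$ and $X_j$ by the equivalence classes of the primes in each slot. This costs a harmless factor $\exp(O(3^k\LL))$. Take a pair of parts $\mathcal A,\mathcal B$ and a base point $p_0\in\mathcal A$. For $\mfp\mid p$, let $\mfp_0\mid p_0$ be the prime in the same slot. We have $\omega_{\mfq\mfp}=(-1)^k\omega_{\mfp\mfq}$. So, by Proposition \ref{prop:symbol}, $\Psi$ differs by a separable function from the function $\Theta$ of Proposition \ref{prop:bilinear} with $\mfq=\mfp_{s'}$ and
\[\theta_p=2\sum_{\mfp\mid p}\omega_{\mfp s'}\,\theta_{\mfp,\mfp_0},\qquad\theta_p'=2\sum_{\mfp\mid p}\omega_{\mfp\bar s'}\,\theta_{\mfp,\mfp_0}.\]

It remains to check that $\xi_p$ is ramified over $p$ when $p\ne p_0$. For $g\in G_K$, put $g'=\jmath g\iota_p^{-1}\in G_K$. Its image in $\Omega$ is that of $g^{-1}$, so $\partial(g')=(-1)^k\partial(g)$. Since $\bar\omega$ has type $k$, \eqref{eq:iota} gives $\varepsilon(\jmath)\varepsilon(\iota_p)\omega_{\bar s\bar s'}=(-1)^{k-1}\omega_{ss'}$. By \eqref{eq:conj},
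\[\xi_p(g\tau_sg^{-1})=2\omega_{ss'}\varepsilon(g)\partial(g)-2\omega_{\bar s\bar s'}\varepsilon(g')\partial(g')=4\omega_{ss'}\varepsilon(g)\partial(g).\]
This is nonzero for suitable $g$, and \eqref{eq:goal} follows from Proposition \ref{prop:bilinear}.
\end{proof}

\begin{proof}[Proof in case (b)]
Type $0$ forces $\omega_{s\bar s}=0$ and $\omega_{\bar s\bar s}=-\omega_{ss}$. If all $\omega_{ss}$ vanish, then $\bar\omega$ has a nonzero entry at distinct indices, and the previous proof applies with $J$ empty.

Otherwise, $\omega_{ss}\ne0$ for a slot $s$ at a split index $j$. Let $i$ be a free index, and fix all coordinates except $p\in X_i$ and $q\in X_j$. The indicator function of $Y$ is an average of functions $\beta_p\beta_q'$. By Proposition \ref{prop:difference}, the pairing agrees on $Y$ with
\[-\omega_{ss}\big(\lg\chi_p(\sigma_s)-\lg\chi_p(\sigma_{\bar s})\big)\]
up to a separable function. Split $X_i$ into residue classes modulo $9$, so that $\chi_{p/p_0}$ is unramified over $3$. Proposition \ref{prop:bilinear} now applies with $L=F$ and $\theta_p=-\theta_p'=-\omega_{ss}\lg\chi_{p/p_0}$, for which $\xi_p=2\theta_p$.
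\end{proof}

\begin{proof}[Proof in case (c)]
The homomorphism $f=f_\phi$ does not depend on $x$. By Kummer theory, $f=\lg\chi_{m_0}$ for an integer $m_0$ composed of primes under $\VV$. Put $L=K(\sqrt[3]{m_0})$. As $\phi\in D_1$ and $\bar\phi=0$, we have $f(\sigma_s)=0$ throughout $Y$. So we may restrict each coordinate to primes whose factors in $K$ split in $L$. Let $i$ be an inert index at which $\psi$ vanishes, and let $s$ be a slot at an index $j$ with $\psi_s=\psi_{\bar s}\ne0$.

Put $\mathbf f(g)=\sum_{\lambda\in\XX_0}\phi_\lambda a_\lambda(g)\in R$. Cut $Y$ into pieces by fixing (C4) for $\lambda\in\XX_0$ only. By Proposition \ref{prop:difference}, the summand on each piece is a constant multiple of $\ee_1\big(\sum_{s'}\psi_{s'}\chi_n(\mathbf f(\sigma_{s'}))\big)$. Fix all coordinates except $p\in X_i$ and $q\in X_j$. If $\partial_p:R\to\FF_3$ is the linear extension of $\lg\chi_p$, then
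\[\chi_n(a)\equiv\chi_{n/p}(a)+\varpi\,\partial_p(a)\pmod{\varpi^2}.\]
Expand the indicator function of the piece in characters, and note that $\chi_q(\sigma_\mfp)=1$ because $p$ is inert. Up to a separable function, each resulting phase is
\[\psi_s\sum_{\mfq\mid q}\partial_p\mathbf f(\sigma_\mfq)\]
plus a linear combination of the quantities $\{\mfp,\mfq\}$, $\{\mfq,\mfp\}$ and $\lg\chi_p(\sigma_\mfq)$ for $\mfq\mid q$. These symbols are those of Definition \ref{def:symbol} with no auxiliary primes.

Subdivide $X_i$ and $X_j$ by equivalence for these symbols, and subdivide $X_i$ further by the values of $\chi_p$ and $\partial_p\mathbf f$ on $\Sigma$. This gives $\exp(O(\LL))$ pairs of parts. Given a part with base point $p_0$, put
\[\chi=\lg\chi_{p/p_0},\qquad h=\partial_p\mathbf f-\partial_{p_0}\mathbf f.\]
Comparing values on $\XX$ shows that $\theta_{\mfp,\mfp_0}=\chi$. By Proposition \ref{prop:symbol}, the phase is, up to a separable function, the function $\Theta$ with $\theta_p=\psi_sh+c_1\chi$ and $\theta_p'=\psi_sh+c_2\chi$ for some constants $c_1,c_2$.

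Consider the ring map $R\to\FF_3[z]/(z^2)$ sending $g\in\Omega$ to $1+z\chi(g)$. It takes $\mathbf f$ to $f+zh$. For $w\in\VV$, this function agrees on $\Sigma_w$ with $f$, and $\chi$ vanishes on $G_w$. At an active prime it vanishes on $\tau_w$, and at $\mfp$ and $\mfp_0$ its value on $\sigma_w$ lies in the invariant submodule $z\FF_3$. So it is a cocycle by Lemma \ref{lem:locglob} (2). That is,
\[h(g_1g_2)=h(g_1)+h(g_2)+\chi(g_1)f(g_2),\quad\text{whence}\quad h(g\tau g^{-1})=h(\tau)-\chi(\tau)f(g)\ \text{ for }\tau\in G_L.\]
Thus $h$ is a homomorphism on $G_L$ that is unramified outside $pp_0$. With $g'$ as in case (a), we have $f(g')=-f(g)$. So for $p\neq p_0$ we get
\[\xi_p(g\tau_\mfp g^{-1})=-2\psi_sf(g)+c_1-c_2.\]
This is nonzero for some $g$, and Proposition \ref{prop:bilinear} finishes the proof.
\end{proof}

\section{\texorpdfstring{The distribution of $3^\infty$-Selmer groups}{The distribution of 3-power Selmer groups}}\label{sec:final}
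\subsection{Exceptional twists}
Let $1\le\nu\le10\LL$, and let $\pi_\nu$ be the number of $n\le H$ with $\nu(n)=\nu$. By the Sathe--Selberg theorem \cite[Chapter II.6]{Ten},
\begin{equation}\label{eq:SS}
\pi_\nu\asymp\frac H{\log H}\cdot\frac{\LL^{\nu-1}}{(\nu-1)!},\qquad\text{so}\qquad\sum_{\nu\le10\LL}\pi_\nu\,\vartheta^\nu\ll H(\log H)^{\vartheta-1}\quad\text{for }0<\vartheta\le1.
\end{equation}
In particular, $\pi_\nu\gg H(\log H)^{-25}$. The number of $n\le H$ with $\nu(n)>10\LL$ is $O(H/\log H)$.

Distinct grids give disjoint sets of integers. If $n\le H$ has $\nu(n)=\nu$ and lies in no good grid, then one of four things happens. Either $n\le\sqrt H$, or $n$ has two prime factors (counted with multiplicity) in one interval, or $n>H(1+\eta)^{-10\LL}$, or $n$ has a square factor exceeding $H^{1/3}$. There are $O(H\eta\LL)=O(3^{-\nu}\pi_\nu)$ such $n$, and we discard them. We write $\EE_\nu$ for $\pi_\nu^{-1}$ times the sum over the remaining $n$ with $\nu(n)=\nu$.

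We recall a weighted form of the Hardy--Ramanujan inequality.

\begin{lemma}\label{lem:HR}
Let $h(n)=\prod_{p\mid n}h(p)$ with $0\le h(p)\le81$. For $x\ge2$ and $r\ge1$,
\[\sum_{n\le x,\ \nu(n)=r}h(n)\ll\frac x{\log x}\cdot\frac1{(r-1)!}\Big(\sum_{p\le x}\frac{h(p)}{p-1}\Big)^{r-1}.\]
\end{lemma}
\begin{proof}
We have $\log x\le\sum\log(x/n')$, summed over the factorizations $n=n'p^a$ with $p\nmid n'$. By Chebyshev's bound, $\sum_{p^a\le x/n'}\log(x/n')\ll x/n'$. Now sum $h(n')/n'$ over the $n'$ with $\nu(n')=r-1$.
\end{proof}

For $n$ in a good grid, let $U$ be the group of classes in $H^1(G_K,M)$ that are unramified outside $\VV$ and trivial at all primes over $p_1\cdots p_r$. It is constant on each class of level $0$. If $v\in D_1$ and $\bar v=0$, then the class of $f_v$ lies in $U$. Let $N^\pm$ be the dimensions of the eigenspaces of \eqref{eq:iota}. Thus $N^+$ counts the $p_i$ modulo which $-3d$ is a square, and $N^-$ counts those modulo which $d$ is a square.

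Call an index \emph{auxiliary} if it is silent and $d$ is generic, or if it is inert and $d$ is special. Given $m\ge1$, let $i_0$ be the $m$-th auxiliary index, or $i_0=r$ if there are fewer than $m$. Indices greater than $i_0$ are called \emph{high}. Put
\[\Err=\begin{cases}
\mathbf 1_{U\ne0}+\min\big(1,\,3^{i_0+4\nu(b)-\min(N^+,N^-)}\big)&\text{if $d$ is generic,}\\[2pt]
\mathbf 1_{U^+\ne0\text{ or }\dim U\ge2}+\mathbf 1_{U\ne0}\,3^{-u(n)}+9^{-u(n)}+3^{i_0+4\nu(b)-r}&\text{if $d$ is special.}
\end{cases}\]

\begin{lemma}\label{lem:err}
Uniformly in $m$ and $\nu$, we have $\EE_\nu(r\cdot\Err)\ll(3/\delta)^m(\vartheta+O(\delta))^\nu$, where $\vartheta=0.95$ if $d$ is generic and $\vartheta=5/9$ if $d$ is special.
\end{lemma}
\begin{proof}
The factor $r\ll(1+\delta)^\nu$ may be ignored. By the \emph{mean} of a weight $h$, we mean $\LL^{-1}\sum_{p\le H}h(p)/(p-1)$.

We start with the terms involving $U$. Fix $b$. Among the classes unramified outside $\VV$, there are $O(81^{\nu(b)})$ choices of an $\iota$-stable subgroup $U_0$ of dimension at most two. Each cuts out a Galois extension of $\Q$ that has degree dividing $9$ over $F$, and whose discriminant has logarithm $O(\LL\log y)$. Its quadratic subfields lie in $F$, so any exceptional zero is bounded away from $1$ by Stark's theorem \cite[Theorem 3]{Sta}. The Chebotarev density theorem of \cite{LO} therefore applies uniformly to primes above $\exp((\log H)^{3\delta})$.

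Let $\mu$ be the density of the primes at which $U_0$ is locally trivial. Apply Lemma \ref{lem:HR} to $n/b\le H/b$, with the weight that is $1$ on such primes above $y$ and $0$ on all others. Its mean is at most $\mu+O(\delta)$. We also have $\sum_{\nu(b)=a}81^a/b\le(O(\delta)\LL)^a/a!$. The binomial theorem and \eqref{eq:SS} show that $U$ contains a subgroup $U_0$ of this kind for a proportion $O((\mu+O(\delta))^\nu)$ of the $n$.

An eigenline corresponds to a cubic field, and has $\mu\le2/3$. If $d$ is special, a line in the plus part corresponds to a cyclic cubic field and has $\mu=1/3$. A plane in the minus part corresponds to $K(\sqrt[3]{m_1},\sqrt[3]{m_2})$ with $m_1,m_2\in\Q$, and has $\mu=\frac12+\frac1{18}=\frac59$. For special $d$, \eqref{eq:u} shows that $u(n)$ is at least the number of inert indices minus $O(1)$. So for a line in the minus part we may include $3^{-u(n)}$ by giving inert primes the weight $1/3$, and the mean drops to $\frac13+O(\delta)$. The term $9^{-u(n)}$ is bounded by a weight of mean $\frac59+O(\delta)$.

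For the terms involving $i_0$, put $y_a=\exp((\log H)^{a\delta})$, and split into $O(1)$ cases according to the integer $a\ge1$ with $y_a<p_{i_0}\le y_{a+1}$. At most $m$ of the primes $p_i\le y_a$ are auxiliary. If $d$ is special, then $3^{i_0+4\nu(b)-r}\le\delta^{-m}h(n)$. Here $h$ is $81$ on primes up to $y$, is $\delta$ on inert primes in $(y,y_a]$, is $1/3$ on primes above $y_{a+1}$, and is $1$ otherwise. Its mean is at most $\frac12+O(\delta)$.

If $d$ is generic, we use $\min(1,z)\le z^{1/10}$ and $3^{(i_0+4\nu(b)-N^\pm)/10}\le(3/\delta)^mh(n)$. Now $h$ is $3$ on primes up to $y$, is $\delta$ on silent primes in $(y,y_a]$, and is $3^{1/10}$ on the other primes in $(y,y_{a+1}]$. Above $y_{a+1}$, it is $3^{-1/10}$ on the primes counted by $N^\pm$ and $1$ on the others. Both $\frac34\cdot3^{1/10}$ and $\frac12(1+3^{-1/10})$ are less than $0.95$, so Lemma \ref{lem:HR} finishes the proof.
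\end{proof}

\subsection{Comparison with the model}
Let $x$ be a uniformly random point of a good grid. Suppose that, on a class of level $k\le\delta\LL/20$, every nontrivial character of some space of forms is given by a test vector. By Theorem \ref{thm:equi} and orthogonality, the $k$-th pairing then takes each value in this space equally often on the class, up to $O(|X|\exp(-(\log H)^{\delta/2}))$. In this situation we call the pairing \emph{uniform}. There are only $\exp(O(\LL^3))$ classes and forms in total. So treating all these conditional laws as exactly uniform changes any probability on $X$ by $O((\log H)^{-100})=O(3^{-\nu})$. We suppress this error below.

We say that $D_k$ is \emph{spread} if every $v\in D_k$ for which $f_v$ has nonzero class in $H^1(G_K,M)$ is nonzero at two or more high indices. In this case $D_k/T\cong V_k/\bar T$, and $D_{k+1}$ is also spread.

\begin{lemma}\label{lem:higher}
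Suppose that there are at least $m$ auxiliary indices. Take a class of level $1\le k\le\delta\LL/20$ on which $D_k$ is spread, and an $\iota$-stable space $V$ with $\bar T\subseteq V\subseteq V_k$. Assume that $m\ge k$ if $d$ is generic, and that $m\ge k\cdot3^{\dim V/\bar T}$ if $d$ is special. Then the $k$-th pairing is uniform among the forms of type $k$ on $V/\bar T$.
\end{lemma}
\begin{proof}
If $d$ is generic, put $V'=V$. If $d$ is special, the first $m$ inert indices give functionals on $V$ that equal $1$ at $(1,\dots,1)$. Some $k$ of these coincide, and we let $V'$ be their common kernel. In both cases $V'$ is an $\iota$-stable complement to $\bar T$, and there are $k$ indices at most $i_0$ that are free for every tensor on $V'$.

Let $\bar\omega\in V'\otimes V'$ be nonzero of type $k$. Its columns lie in $V_k$, so it has a nonzero row at some high index $i$. That row also lies in $V_k$, so it is nonzero at a second index. Hence any lift of $\bar\omega$ is a test vector of kind (a).
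\end{proof}

\begin{proposition}\label{prop:base}
On a class of level $0$, the law of $(t_1^\pm,t_2^\pm)$ is within $O(r\cdot\Err)$ in total variation of its law in the model with $u=u(n)$. Except with probability $O(r\cdot\Err)$, there are at least $m$ auxiliary indices and $D_2$ is spread.
\end{proposition}
\begin{proof}
We may assume that $\Err$ is small. Then there are at least $m$ auxiliary indices and at least two high indices. Moreover $U=0$ if $d$ is generic, while $U^+=0$ and $\dim U\le1$ if $d$ is special.

Put $e^\pm=\dim(V_0/\bar T)^\pm$. Admissibility imposes at most $\sum_{w\in\VV}\dim H^1(G_w,M)$ conditions, so $e^\pm\ge N^\pm-4\nu(b)-O(1)$. The vectors of $V_0$ that vanish at a given auxiliary index form an $\iota$-stable complement to $\bar T$. Test vectors of kind (b) therefore show that the pairing of level $0$ is uniform on $V_0/\bar T$. By Lemma \ref{lem:zero}, $V_1/\bar T$ consists of the two kernels of a random $e^+\times e^-$ matrix. If $U=0$, then $V_1/\bar T\cong\Sel_n[\varpi]$, so $e^--e^+=u$ by \eqref{eq:index}. In that case $(t_1^+,t_1^-)$ follows \eqref{eq:start} up to $O(3^{-\max(e^+,e^-)})$.

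Call an eigenvector of $\iota$ in $\FF_3^{\mathcal S}$ \emph{short} if it is nonzero at no more than one high index. There are $O(r3^{i_0})$ short vectors, and no nonzero one lies in $\bar T$. A nonzero short vector of sign $\pm$ lies in $V_1$ with probability at most $3^{-e^\mp}$. If $d$ is generic, it follows that $D_1$ is spread except with probability $O(r\cdot\Err)$. Lemma \ref{lem:higher} with $k=1$ then completes the proof in this case.

Now let $d$ be special, so that $N^-=r$. If $U=0$, we discard the event $t_1^+\ge2$, which has probability $O(9^{-u}+3^{-e^-})$. If $U\ne0$, then $t_1^+=\dim V_1^+$ and $u-1\le e^--e^+\le u$. In this case we discard the event $t_1^+\ge1$, which has probability $O(3^{-u})$ both here and in the model.

On each remaining class of level $1$, the space $D_1^-$ is the preimage of $V_1^-$, and the forms of type $1$ are just the alternating forms on $D_1^-/T$. The vectors in $D_1^-$ satisfy $v_s=v_{\bar s}$. Those that vanish at the index $1$ form a complement to $T$. Let $\omega$ be a nonzero antisymmetric tensor on this complement. If $\bar\omega\ne0$, then its nonzero entries occur at distinct indices and the index $1$ is free, so $\omega$ is a test vector of kind (a). If $\bar\omega=0$, then $\omega=\phi\otimes\psi-\psi\otimes\phi$, where $f_\phi$ spans $U$ and $\bar\psi\notin\bar T$. The pairing takes the same value on $\omega$ as on $\phi\otimes2\psi$. We may add an element of $T$ to $\psi$ so that it vanishes at an inert index, and this gives a test vector of kind (c). So the first pairing is uniform, which proves the first claim.

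If $D_2$ is not spread, it contains a nonzero eigenvector $v$ with $\bar v$ short. A given element of $D_1^-\setminus T$ lies in $D_2$ with probability $3^{1-t_1^-}\le3^{1-u}$. So a nonzero short vector lifts to $D_2$ with probability at most $3^{-e^-}$ if its sign is $+$, and with probability $O(3^{-e^+-u})=O(3^{-e^-})$ if its sign is $-$. The case $\bar v=0$ needs $U\ne0$, and then has probability $O(3^{-u})$. The total is $O(r\cdot\Err)$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=2k\cdot3^{r_1}$. By \eqref{eq:ranks}, the event counted by $N_d(\rr,H)$ depends only on the $t_j^\pm$ with $j\le2k$. If $d$ is special, it forces $\dim D_2/T\le t_1^++t_2^-=r_1$. We apply Proposition \ref{prop:base}, and then Lemma \ref{lem:higher} with $V=V_j$ at each level $2\le j<2k$. On each class of level $0$, the event thus has probability $P_{u(n)}(\rr)+O(r\cdot\Err)$. Lemma \ref{lem:err} and \eqref{eq:SS} give
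\[N_d(\rr,H)=\sum_{n\le H}P_{u(n)}(\rr)+O\big(H(\log H)^{\vartheta-1+O(\delta)}\big).\]
For special $d$ we have $\vartheta-1=-4/9$. Part (1) follows on taking $\delta$ small and inserting Lemmas \ref{lem:model} and \ref{lem:SD}.

For generic $d$, subtract $\alpha_{r_1}\Pi(\rr)$ from each term with $u(n)\equiv r_1\bmod2$. What remains is $O(3^{-|u(n)|})$ by Lemma \ref{lem:model}. Part (2) follows from Lemma \ref{lem:SD} and \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Put $k_0=\lceil\delta^2\nu\rceil\le\delta\LL/20$ and $m=9k_0$, so that $(3/\delta)^m\ll(1+O(\delta))^\nu$. Taking $\delta$ to be a small absolute constant, Lemma \ref{lem:err} gives $\EE_\nu(r\cdot\Err)\ll0.96^\nu$.

Write $t_k=t_k^++t_k^-$. This sequence decreases to $r_{3^\infty}(d,n)$. Condition on a class of even level $2\le k<k_0$ for which $D_2$ is spread and $t_k\ge2$. If both $t_k^\pm$ are positive, apply Lemma \ref{lem:higher} at level $k$ to a plane meeting both eigenspaces. Otherwise $D_{k+1}=D_k$, and we apply it at level $k+1$ to any plane. Either way, the pairing is nonzero on this plane with probability $2/3$, and then $t_{k+2}\le t_k-2$.

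So, in passing from $k$ to $k+2$, the expectation of $3^{t_k}\mathbf 1_{t_k\ge2}$ is multiplied by at most $\frac13+\frac23\cdot\frac19=\frac{11}{27}$. On a class of level $2$ with $D_2$ spread, the corank is therefore at least two with probability
\[O\big(\min(1,\,3^{t_2}(11/27)^{k_0/2})\big).\]
The kernel of a random alternating matrix has expected size at most $4$, so $3^{t_2}$ has expectation at most $16$ in the model. By Proposition \ref{prop:base}, the proportion of twists with corank at least two is $O((11/27)^{k_0/2}+0.96^\nu)$. This is the first claim.

By \eqref{eq:SS}, and after decreasing $c$, only $O(H(\log H)^{-c})$ integers $n\le H$ have corank at least two. For $n$ in a good grid, the corank has the parity of $u(n)$, by \eqref{eq:index} and because every pairing has even rank. The second claim now follows from Lemma \ref{lem:SD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubes}]
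The root number of $E_{d,n}$ is $(-1)^{r_{3^\infty}(d,n)}$ by \cite{DD}. A CM elliptic curve over $\Q$ with finite $3^\infty$-Selmer group has nonzero central $L$-value by \cite[Theorem 1.1]{BT1}. Unless $n$ is a cube or twice a cube, it is a sum of two rational cubes exactly when $E_{-432,n}$ has positive rank. All three claims now follow from Theorem \ref{thm:rank}.
\end{proof}

\end{document}
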